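\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Quest}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Tropical bases and the necessity of green to red sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fock and Goncharov predicted that an upper cluster algebra has a basis parametrized by tropical points. This is known for seeds with a green to red sequence. We prove the converse for all skew-symmetrizable seeds of full rank, up to one obstruction modelled on the Markov quiver. If such a basis exists, then either there is a green to red sequence, or some seed has a subseed of corank one whose cluster variables all have positive degree. It follows that the conclusion of Qin's basis theorem is equivalent to its hypothesis.

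We deduce that a non-degenerate quiver with potential has a green to red sequence if and only if it is Jacobi-finite and the obstruction is absent. Away from the obstruction, the Fock--Goncharov conjecture is therefore equivalent to Jacobi-finiteness, and Qin's weak genteelness conjecture is true.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background: when do tropical points parametrize a basis?}

The duality conjecture of Fock and Goncharov \cite{FG} asks for a basis of an upper cluster algebra $\cU$ indexed by the tropical points of the Langlands dual cluster variety. It fails in general \cite{GHK}, so the problem is to find the seeds for which it holds.

The main sufficient condition is \emph{injective-reachability}, that is, the existence of a green to red sequence in the sense of Keller \cite{Kel}. Under this condition and a full rank assumption, Gross, Hacking, Keel and Kontsevich \cite{GHKK} proved that the theta functions form a basis. Under the same assumptions, Qin \cite{Qin} classified all bases parametrized by tropical points, showed that each of them contains the cluster monomials, and constructed the generic basis.

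The condition is not necessary. The Markov quiver has no green to red sequence, yet its theta functions are Laurent polynomials (see \cite{Zhou}), and it has a non-degenerate potential with finite dimensional Jacobian algebra \cite[Example 4.3]{Pla}. The reason that no green to red sequence exists is elementary. The cluster algebra has a grading in which every cluster variable has positive degree \cite{BFZ}, whereas a green to red sequence would reverse the degrees. The same mechanism works for all once-punctured closed surfaces \cite{Lad} and for the quiver $X_7$ \cite{Sev}. Since injective-reachability passes to full subquivers \cite{Mul}, it also rules out every quiver containing one of these.

\begin{Quest}\label{q:main}
Suppose that $\cU$ has a basis parametrized by tropical points, or that the Jacobian algebra is finite dimensional. Can anything other than a positive grading prevent the existence of a green to red sequence?
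\end{Quest}

We show that nothing else can. As far as we know, this was previously accessible only in classes which can be examined case by case, such as quivers with three vertices and quivers of finite mutation type; see the survey \cite{DK}.

\subsection{Main results and comments}

Consider a skew-symmetrizable seed with $n$ unfrozen vertices. We assume that its extended exchange matrix $\tB$ has full rank, and we write $B$ for the principal part and $\cU$ for the upper cluster algebra over $\Z$, with the frozen variables inverted. In each seed put $y_k=\prod_i x_i^{b_{ik}}$.

Following \cite{Qin}, an element of $\cU$ is \emph{pointed at a tropical point} if, in every seed $t$, it has the form $x^{g^t}F^t(y)$, where $F^t$ is a polynomial with constant term $1$ and the vectors $g^t$ are related by the tropical transformations. The tropical point is the family $(g^t)_t$. A basis is \emph{parametrized by tropical points} if it consists of one element pointed at each tropical point.

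A \emph{face} is the mutation pattern generated by a principal submatrix of the matrix $B$ of some seed. The whole pattern counts as a face. For quivers, faces come from the full subquivers of the quivers in the mutation class. The \emph{corank} of a face is that of its matrices.

A vector $\delta$ with $\delta^TB=0$ grades the coefficient-free cluster algebra by $\deg x_i=\delta_i$. A nonempty face is \emph{positively graded} if it has such a grading in which all of its cluster variables have positive degree.

\subsubsection*{The converse of the basis theorem}

\begin{Thm}\label{thm:main}
For a skew-symmetrizable seed of full rank, the following are equivalent.
\begin{enumerate}
\item[(a)] The seed is injective-reachable.
\item[(b)] $\cU$ contains an element pointed at each tropical point, and no face is positively graded.
\item[(c)] $\cU$ has a basis parametrized by tropical points, and every such basis contains all cluster monomials.
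\end{enumerate}
\end{Thm}

The implication (a)$\Rightarrow$(c) is part of \cite[Theorem 1.2.1]{Qin}. The main new implication is (b)$\Rightarrow$(a), which produces a finite mutation sequence from the existence of regular functions. The elements in (b) are not required to be positive or to span $\cU$. They exist, for example, when all theta functions are Laurent polynomials, and hence whenever the full Fock--Goncharov conjecture of \cite{GHKK} holds; see \cite[Appendix A]{Qin}.

We prove the following more precise statement.

\begin{Thm}[Minimal obstructions]\label{thm:minimal}
Suppose that $\cU$ contains an element pointed at each tropical point. Then every face which is minimal among the faces that are not injective-reachable has corank one and is positively graded. In particular, it has an odd number of vertices.
\end{Thm}

\subsubsection*{Jacobian algebras}

Injective-reachability implies that the Jacobian algebra is finite dimensional, and the converse fails; see \cite[Remark 1.2.7]{Qin}. Our next result determines exactly when it fails.

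\begin{Thm}\label{thm:jacobian}
Let $Q$ be a quiver without loops or $2$-cycles and $W$ a non-degenerate potential over $\C$. Then $Q$ has a green to red sequence if and only if the Jacobian algebra $J_{(Q,W)}$ is finite dimensional and no face of $Q$ is positively graded.
\end{Thm}

\begin{Cor}\label{cor:equivalence}
Suppose that $Q$ has no positively graded face of corank one, and choose coefficients of full rank. The following are equivalent.
\begin{enumerate}
\item $Q$ has a green to red sequence.
\item $\cU$ has a basis parametrized by tropical points.
\item All theta functions are Laurent polynomials.
\item Some non-degenerate potential on $Q$ is Jacobi-finite.
\item Every non-degenerate potential on $Q$ is Jacobi-finite.
\end{enumerate}
When they hold, the generic cluster characters form a basis of $\cU$, and the stability and cluster scattering diagrams are equivalent.
\end{Cor}

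The last assertion is the weak genteelness conjecture \cite[Conjecture 6.3.2]{Qin} for these quivers. Some restriction is needed, because the two scattering diagrams differ for the Markov quiver \cite{CMQ}.

\begin{Rem}[Scope]
We do not decide the Fock--Goncharov conjecture for seeds which have a positively graded face. We also do not settle the reachability of arbitrary rigid objects, or \cite[Conjecture 6.1.3]{Qin}. See Section \ref{sec:discussion}.
\end{Rem}

\subsubsection*{Key points in the proofs}

We tropicalize products of pointed elements which depend only on the $y$-variables. The resulting \emph{balanced functions} are piecewise linear, and convex in the coordinates of every seed. Convexity of this kind is central in \cite{FG,GHKK}, and tropical $F$-polynomials are studied in \cite{Fei,Cao}. We also use two ideas of Qin: freezing vertices \cite{Qin2}, and recognizing a cluster monomial from its tropical point \cite[Lemma 1.2.8]{Qin}.

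The main step is a minimum principle (Proposition \ref{prop:principle}). Suppose that the pointed elements exist, that all proper faces are injective-reachable, and that the grading obstruction is absent. Then a balanced function which is non-negative on the cluster fan is non-negative everywhere. To prove this, we deform a linear program to one whose solution lies in a cluster cone. An induction over the faces shows that the solution cannot leave the cluster fan during the deformation.

We then distinguish two cases. If the cluster fan positively spans the ambient space, we find a balanced function which shows that the negative orthant is a cluster cone. If it does not, we apply the minimax theorem to the skew-symmetric form of the seed, and obtain a balanced function violating the minimum principle.

\subsection{Contents}

Section \ref{sec:prelim} fixes notation and states the known results that we use. Section \ref{sec:balanced} introduces balanced functions, and Section \ref{sec:principle} proves the minimum principle. The main results are deduced in Section \ref{sec:results}. Section \ref{sec:discussion} gives two consequences and the remaining questions.

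\section{Preliminaries}\label{sec:prelim}

\subsection{Patterns, faces and pointed data}

We write $[a]_+=\max(a,0)$ and denote the unit vectors by $e_i$. Inequalities between vectors are coordinatewise.

A \emph{pattern} on $n$ vertices is a family $\cB=(B^t)$ of $n\times n$ integer matrices, indexed by the vertices $t$ of the $n$-regular tree and related by mutations. We call the indices $t$ seeds. We fix $D=\operatorname{diag}(d_i)$, with positive integers $d_i$, such that every $DB^t$ is skew-symmetric. The opposite pattern is $-\cB=(-B^t)$. When $t$ and $t'=\mu_kt$ are understood, we omit the superscript $t$ and replace the superscript $t'$ by a prime.

For a seed $t$ and $J\subset\{1,\dots,n\}$, the face $(t,J)$ consists of the $J\times J$ submatrices of the $B^s$, where $s$ runs over the seeds reached from $t$ by mutations in $J$. It is \emph{proper} if $|J|<n$. A face of a face is a face. The projection of $v\in\R^n$ to $\R^J$ is denoted by $v_J$.

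\begin{Def}
A \emph{pointed datum} $u$ is a family $(g_u^t,F_u^t)_t$, where $g_u^t\in\Z^n$ and $F_u^t\in\Z[y_1,\dots,y_n]$ has constant term $1$, such that for $t'=\mu_kt$ and $i\neq k$,
\begin{gather}
g'_k=-g_k,\qquad g'_i=g_i+[b_{ik}]_+[g_k]_+-[-b_{ik}]_+[-g_k]_+,\label{eq:g}\\
F(y)=y_k^{[g_k]_+}(1+y_k)^{-g_k}F'(y').\label{eq:F}
\end{gather}
Here
\begin{equation}\label{eq:y}
y'_k=y_k^{-1},\qquad y'_i=y_i\,y_k^{[b_{ki}]_+}(1+y_k)^{-b_{ki}}.
\end{equation}
The datum is \emph{elementary} if $g_u^t=\pm e_i$ for some $t$ and $i$.
\end{Def}

Formula \eqref{eq:g}, applied to all coordinates including the frozen ones, is the tropical transformation of \cite{Qin}. Together with the exchange relation $x'_k=x_k^{-1}\prod_ix_i^{[-b_{ik}]_+}(1+y_k)$, it gives
\[
(x')^{g'}=x^g\,y_k^{[g_k]_+}(1+y_k)^{-g_k}.
\]
So an element of $\cU$ pointed at a tropical point gives a pointed datum, once we forget the frozen coordinates of its degrees.

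A pointed datum $u$ restricts to a pointed datum $u|_J$ of the face $(t,J)$: replace $g^s$ by $g^s_J$, and set $y_i=0$ in $F^s$ for $i\notin J$. This is compatible with \eqref{eq:F}, because for $k\in J$ and $i\notin J$ the quotient $y'_i/y_i$ depends only on $y_k$. It is the freezing operation of \cite{Qin2}.

\subsection{Cluster monomials and injective-reachability}

Let $x_{i;s}$ be the unfrozen cluster variables of the seed $s$. We use the following known results.

\begin{Thm}\label{thm:known}
Let $\cB$ be any pattern.
\begin{enumerate}
\item \cite{FZ4,GHKK} Every cluster monomial defines a pointed datum. On the monomials of one cluster, $g^t$ is additive and $F^t$ is multiplicative. For any $s$ and $t$, the vectors $g^t_{x_{i;s}}$ form a basis of $\Z^n$ and lie in a common closed orthant.
\item \cite{CL} For every seed $s$ and face $(t,J)$, there is a seed $s'$ of the face such that all the vectors $(g^t_{x_{i;s}})_J$ are $g$-vectors of cluster monomials of the face in the seed $s'$.
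\end{enumerate}
\end{Thm}

Part (2) is the enough $g$-pairs property of Cao and Li. For quivers, see also \cite{Mul}.

The seeds with matrices $\tB$ and $-\tB$ have the same cluster variables and inverse $y$-variables. Applying (1) to $-\cB$, we see that the polynomial $F_x^t$ of a cluster monomial $x$ has a monomial $y^{m_x^t}$ divisible by all its other monomials, and that the \emph{codegree}
\begin{equation}\label{eq:codegree}
\eta_x^t=g_x^t+B^tm_x^t
\end{equation}
is the $g$-vector of $x$ for $-\cB$.

The pattern is \emph{injective-reachable} if, for some seeds $s$ and $t$, the vectors $g^t_{x_{i;s}}$ are $-e_1,\dots,-e_n$ in some order. In that case such an $s$ exists for every $t$, and the condition is equivalent to the existence of a green to red sequence; see \cite[Section 2.3]{Qin} and \cite{Mul}.

\subsection{The cluster fan}

Let $V$ be the space of families $\theta=(\theta^t)_t$ of vectors in $\R^n$ such that, for $t'=\mu_kt$ and $i\neq k$,
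\begin{equation}\label{eq:theta}
\theta'_k=-\theta_k,\qquad
\theta'_i=\theta_i+[b_{ki}]_+\theta_k+b_{ki}[-\theta_k]_+.
\end{equation}
This is the tropical form of \eqref{eq:y}: if $y_i=e^{-r\theta_i}$ for all $i$, then $-r^{-1}\log y'_i\to\theta'_i$ as $r\to\infty$. Each map $\theta\mapsto\theta^t$ identifies $V$ with $\R^n$, and we call it the \emph{chart} $t$. Put
\[
C_t=\{\theta\in V\mid\theta^t\geq0\},\qquad |\Sigma|=\bigcup_tC_t.
\]
The $C_t$ are the \emph{cluster cones}, and $|\Sigma|$ is the support of the cluster fan.

Since $d_ib_{ik}=-d_kb_{ki}$, the vectors $D^{-1}\theta^t$ obey \eqref{eq:g} for $-\cB$, and the vectors $-D^{-1}\theta^t$ obey \eqref{eq:g} for $\cB$. Theorem \ref{thm:known} for $-\cB$ therefore gives the following.
\begin{itemize}
\item In the chart $t$, the cone $C_s$ is spanned by the linearly independent vectors $D\eta^t_{x_{i;s}}$.
\item In every chart, $C_s$ lies in a closed orthant (\emph{sign-coherence}).
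\item The map $\theta\mapsto\theta_J^t$ sends $C_s$ into a cluster cone of the face $(t,J)$.
\end{itemize}

\begin{Lem}\label{lem:negative}
The following are equivalent: $\cB$ is injective-reachable; the negative orthant of some chart is contained in a cluster cone; the negative orthant of every chart is a cluster cone. Faces of injective-reachable patterns are injective-reachable.
\end{Lem}

\begin{proof}
By sign-coherence, a cluster cone containing an orthant is equal to it. By the two descriptions of \eqref{eq:theta} above, the equality $C_s=\{\theta^t\leq0\}$ says both that $-\cB$ is injective-reachable with initial seed $t$ and final seed $s$, and that $\cB$ is injective-reachable with initial seed $s$ and final seed $t$. The equivalences follow from independence of the initial seed. For the last claim, project the negative orthant of the chart $t$ to $\R^J$.
\end{proof}

\section{Balanced functions}\label{sec:balanced}

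\subsection{Tropical $F$-polynomials}

For a pointed datum $u$ and $\theta\in\R^n$, define
\[
\psi_u^t(\theta)=\max\{-m\cdot\theta\mid m\in\supp F_u^t\},
\]
where $\supp$ denotes the set of exponents. This function is convex, piecewise linear and non-negative, and it vanishes for $\theta\geq0$.

Substitute $y_i=e^{-r\theta_i}$ in \eqref{eq:F} and let $r\to\infty$. For generic $\theta$, each of $F$ and $F'$ has a unique dominant monomial, so no cancellation occurs. Comparing growth rates gives
\begin{equation}\label{eq:psi}
\psi_u^t(\theta)=\psi_u^{t'}(\theta')-[g_{u,k}]_+\theta_k-g_{u,k}[-\theta_k]_+.
\end{equation}
By continuity this holds for all $\theta$.

\begin{Lem}\label{lem:yk}
If $g^t_{u,k}<0$, then $\psi_u^t(\theta)\geq[-\theta_k]_+$.
\end{Lem}

\begin{proof}
After restriction to $J=\{k\}$, equation \eqref{eq:F} reads $F(y_k)=(1+y_k)^{-g_k}F'(y_k^{-1})$. The left side is a polynomial, so $F'=1$. Hence $e_k\in\supp F_u^t$.
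\end{proof}

Part (1) of the next lemma is a form of \cite[Lemma 1.2.8]{Qin}.

\begin{Lem}\label{lem:unique}
(1) In an injective-reachable pattern, a pointed datum $u$ with $g_u^t\geq0$ or $g_u^t\leq0$ for some $t$ is a cluster monomial.

(2) In any pattern, the restriction of an elementary datum to an injective-reachable face is a cluster monomial of that face.
\end{Lem}

\begin{proof}
(1) By injective-reachability we may assume $g_u^t\geq0$. Let $x$ be the cluster monomial of $t$ with the same $g$-vector. By \eqref{eq:psi}, the function $\psi_u^s(\theta^s)-\psi_x^s(\theta^s)$ on $V$ does not depend on $s$. It therefore vanishes on every $C_s$, and in particular on the negative orthant of the chart $t$. As $\psi_x^t=0$, we get $\psi_u^t(-1,\dots,-1)=0$. Thus $F_u^t=1$ and $u=x$.

(2) Either $g_u$ is the family of $g$-vectors of a cluster variable of $\cB$, or $-g_u$ is that of a cluster variable of $-\cB$. By Theorem \ref{thm:known}(2), the $g$-vector of the restriction is non-negative or non-positive in some seed of the face. Now apply (1).
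\end{proof}

\begin{Lem}[Localization]\label{lem:local}
Work in the chart $t$. Let $\theta_0\geq0$ and $J=\{j\mid\theta_{0,j}=0\}$. Let $u$ be a pointed datum and $s$ a seed of the face $(t,J)$. For all $\theta$ close enough to $\theta_0$:
\begin{enumerate}
\item $\psi_u^t(\theta)=\psi^t_{u|_J}(\theta_J)$;
\item $\theta\in C_s$ if and only if $\theta_J$ lies in the cluster cone of the face at $s$.
\end{enumerate}
\end{Lem}

\begin{proof}
An exponent $m$ not supported on $J$ has $-m\cdot\theta<0$ near $\theta_0$, so it does not contribute to the maximum. This proves (1). Mutations in $J$ fix the vector $\theta_0$ and act on $\theta_J$ by the rule of the face. Near $\theta_0$ they keep the other coordinates positive. This proves (2).
\end{proof}

\subsection{Balanced functions and norms}

\begin{Def}\label{def:balanced}
A function $h\colon V\to\R$ is \emph{balanced} if, in some chart $t$, it has a presentation
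\begin{equation}\label{eq:balanced}
h(\theta)=\ell\cdot\theta+\sum_uc_u\psi_u^t(\theta),
\qquad B^t\ell+\sum_uc_ug_u^t=0.
\end{equation}
Here $\ell\in\R^n$, the sum runs over finitely many elementary data, and $c_u\in\R_{\geq0}$. We call $h$ \emph{full} if it has a presentation in which all the variables of some cluster have positive coefficients. A \emph{norm} is a full balanced function which is positive on $V\setminus\{0\}$.
\end{Def}

When $\ell$ and the $c_u$ are integral, $h$ is the tropicalization of $y^{-\ell}\prod_uF_u^{c_u}$. The second equation in \eqref{eq:balanced} says that this expression equals $\prod_u(x^{g_u}F_u)^{c_u}$ when the frozen variables are set to $1$.

\begin{Lem}\label{lem:charts}
A balanced function has a presentation in every chart, with the same coefficients $c_u$. In particular, it is convex in every chart, and non-negative combinations of balanced functions are balanced.
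\end{Lem}

\begin{proof}
Let $t'=\mu_kt$, and put $\gamma=\sum c_ug_u$ and $a=\sum c_u[g_{u,k}]_+$. By \eqref{eq:theta} and \eqref{eq:psi},
\begin{align*}
h={}&\sum_{i\neq k}\ell_i\theta'_i+\Big(\ell_k-\sum_j[b_{kj}]_+\ell_j-a\Big)\theta_k\\
&-(B\ell+\gamma)_k[-\theta_k]_++\sum_uc_u\psi_u^{t'}(\theta').
\end{align*}
The coefficient of $[-\theta_k]_+$ is zero. So $h=\ell'\cdot\theta'+\sum c_u\psi_u^{t'}(\theta')$, where
\[
\ell'_i=\ell_i\quad(i\neq k),\qquad \ell'_k=-\ell_k+\sum_j[b_{kj}]_+\ell_j+a.
\]
We have $(B'\ell'+\gamma')_k=-(B\ell+\gamma)_k=0$. For $i,j\neq k$ the mutation rule is $b'_{ij}=b_{ij}+b_{ik}[b_{kj}]_++[-b_{ik}]_+b_{kj}$. Together with \eqref{eq:g}, it gives
\begin{align*}
(B'\ell')_i&=(B\ell)_i+[-b_{ik}]_+(B\ell)_k-b_{ik}a,\\
\gamma'_i&=\gamma_i+[-b_{ik}]_+\gamma_k+b_{ik}a.
\end{align*}
The sum of these two expressions is zero.
\end{proof}

\begin{Lem}\label{lem:norm}
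(1) Let $h$ be full, with positive coefficients on the cluster of $t$. For any $v\in\R^n$ and small $|\varepsilon|$, the function $h+\varepsilon\,v\cdot\theta^t$ is full and balanced.

(2) Suppose that there are pointed data $u_i$ with $g_{u_i}^t=-e_i$ for $1\leq i\leq n$. Then $N_t=\sum_i\psi_{u_i}^t$ is a non-negative full balanced function with zero set $C_t$. Moreover, a norm exists.
\end{Lem}

\begin{proof}
(1) Replace $\ell$ by $\ell+\varepsilon v$, and subtract $\varepsilon(B^tv)_i$ from the coefficient of $x_{i;t}$. This works because $\psi^t_{x_{i;t}}=0$.

(2) Take $\ell=0$, and coefficient $1$ for each $x_{i;t}$ and each $u_i$. Lemma \ref{lem:yk} gives $N_t\geq\sum_i[-\theta_i^t]_+$, so the zero set is $C_t$. By (1), the function $N_t+\varepsilon\sum_i\theta^t_i$ is a norm for small $\varepsilon>0$.
\end{proof}

\subsection{Gradings}

Let $\ell\in\ker B^t$ and $\mu(\theta)=\ell\cdot\theta^t$. Both $\mu$ and $-\mu$ are balanced, with all $c_u=0$. By Lemma \ref{lem:charts}, $\mu$ is given by a vector of $\ker B^s$ in every chart $s$.

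The map $\ell\mapsto\delta=D\ell$ identifies $\ker B^t$ with the space of gradings. By \eqref{eq:codegree},
\[
\mu(D\eta_x^t)=\delta\cdot\eta_x^t=\delta\cdot g_x^t=\deg x
\]
for each cluster variable $x$. We therefore also call $\mu$ a \emph{grading}. The pattern is positively graded exactly when some grading is positive on $|\Sigma|\setminus\{0\}$. By Lemma \ref{lem:negative}, a nonempty injective-reachable pattern is never positively graded.

Call a pattern \emph{exceptional} if it has corank one and is positively graded. If $B$ is invertible, each elementary datum $u$ defines a balanced function
\[
h_u(\theta)=-\big((B^t)^{-1}g_u^t\big)\cdot\theta^t+\psi_u^t(\theta^t),
\]
independent of $t$ by Lemma \ref{lem:charts}. In this case the function \eqref{eq:balanced} equals $\sum c_uh_u$.

\begin{Lem}\label{lem:signs}
Suppose that all proper faces are injective-reachable.
\begin{enumerate}
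\item If $B$ is invertible, each $h_u$ is negative at some point of $|\Sigma|$.
\item If $B$ is singular and the pattern is not exceptional, some grading takes both signs on $|\Sigma|$.
\end{enumerate}
\end{Lem}

\begin{proof}
Suppose that, in a chart $t$, a vector $\ell\neq0$ has $\ell_i=0$. Choose $j$ with $\ell_j\neq0$, and let $J$ be the complement of $i$. The face $(t,J)$ is injective-reachable, so both $\pm e_j$ lie in its cluster fan. By Lemma \ref{lem:local}(2), the points $\theta_\pm=e_i\pm\varepsilon e_j$ lie in $|\Sigma|$ for small $\varepsilon>0$. The linear form $\ell$ takes opposite nonzero values on them.

(1) Choose $t$ with $g_u^t=\pm e_i$, and put $\ell=-B^{-1}g_u$. From $\ell^TDB\ell=0$ we get $\ell_i=0$. The datum $u|_J$ has $g$-vector zero, so it equals $1$ by Lemma \ref{lem:unique}. Lemma \ref{lem:local}(1) gives $h_u(\theta_\pm)=\ell\cdot\theta_\pm$, and one of these values is negative.

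(2) If some nonzero grading has a zero coordinate in some chart, the first paragraph applies. Such a grading exists when the corank is at least two. In the remaining case the corank is one, and a nonzero grading gives every cluster variable a nonzero degree. Both signs occur because the pattern is not exceptional.
\end{proof}

\section{A minimum principle}\label{sec:principle}

\subsection{Statement}

In this section we assume the following.
\begin{enumerate}
\item[(H1)] Every proper face is injective-reachable.
\item[(H2)] For all $t$ and $i$, there is a pointed datum $u$ with $g_u^t=-e_i$.
\item[(H3)] The pattern is not exceptional.
\end{enumerate}
An injective-reachable pattern satisfies all three conditions. By (H2) and Lemma \ref{lem:norm}, norms and the functions $N_t$ exist.

For a non-negative balanced function $h$, let $Z(h)$ be its zero set. It is a closed convex cone in every chart.

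\begin{Prop}[Minimum principle]\label{prop:principle}
Assume \textup{(H1)--(H3)}.
\begin{enumerate}
\item A balanced function which is non-negative on $|\Sigma|$ is non-negative on $V$.
\item If $h$ is a non-negative full balanced function, then $Z(h)$ is contained in a single cluster cone.
\end{enumerate}
\end{Prop}

The proof is by induction on $n$, the case $n=0$ being trivial. For the rest of the section we assume the proposition for patterns with fewer vertices. By (H1), it then applies to every proper face.

\subsection{Zero sets which meet the cluster fan}

\begin{Lem}\label{lem:trap}
Let $h$ be a non-negative full balanced function. If $Z(h)$ contains a nonzero point of $|\Sigma|$, then $Z(h)$ is contained in a cluster cone.
\end{Lem}

\begin{proof}
Write $Z=Z(h)$.

(i) We first show that each nonzero $\theta_0\in Z\cap|\Sigma|$ has a neighbourhood in which $Z$ is contained in a single cluster cone.

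Work in a chart $t$ with $\theta_0\geq0$, and let $J=\{j\mid\theta_{0,j}=0\}$. Take a presentation \eqref{eq:balanced} with positive coefficients on the cluster of a seed $s$. On $C_t$ we have $h=\ell\cdot\theta$. Hence $\ell\geq0$, and $h(\theta_0)=0$ forces $\ell_i=0$ for $i\notin J$. By Lemma \ref{lem:local}(1), near $\theta_0$ we have $h(\theta)=h_J(\theta_J)$, where
\[
h_J(\xi)=\ell_J\cdot\xi+\sum_uc_u\psi^t_{u|_J}(\xi).
\]
By homogeneity, $h_J\geq0$ on $\R^J$. Since $\ell$ is supported on $J$,
\[
B_{J\times J}\,\ell_J+\sum_uc_u(g_u)_J=0.
\]
By (H1) and Lemma \ref{lem:unique}(2), every $u|_J$ is a cluster monomial. Its $g$-vector and its function $\psi$ are the sums of those of its factors. So $h_J$ is a balanced function of the face $(t,J)$.

By Theorem \ref{thm:known}(2) and Lemma \ref{lem:unique}, the restrictions of the $x_{i;s}$ are monomials in one cluster of the face. Their $g$-vectors span $\R^J$, so every variable of that cluster occurs in one of them. Thus $h_J$ is full. By induction, $Z(h_J)$ lies in one cluster cone of the face. Lemma \ref{lem:local}(2) now gives the claim.

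(ii) Fix such a point $\theta_0$ and a cluster cone $C$ containing $Z$ near $\theta_0$. Work in the chart in which $C$ is the positive orthant. Let $z\in Z\setminus\R\theta_0$. The segment $[\theta_0,z]$ lies in $Z\setminus\{0\}$, and an initial part of it lies in $C$.

Suppose that $z\notin C$. Then the last point $\theta_1$ of the segment in $C$ is an interior point of the segment. Some coordinate vanishes at $\theta_1$ and is negative after $\theta_1$. Being affine on the segment, this coordinate is positive before $\theta_1$. But by (i), a piece of the segment around $\theta_1$ lies in one cluster cone. This contradicts sign-coherence.

Hence $Z\setminus\R\theta_0\subset C$. If $Z$ is not contained in the line $\R\theta_0$, then $Z$ is the closure of $Z\setminus\R\theta_0$, and we are done. We are also done if $Z=\R_{\geq0}\theta_0$.

(iii) It remains to exclude $Z=\R\theta_0$. In that case, in the chart of (ii),
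\[
0=h(\theta_0)+h(-\theta_0)=\sum_uc_u\psi_u(-\theta_0).
\]
Choose $k$ with $\theta_{0,k}>0$. By Lemma \ref{lem:yk}, $g_{u,k}\geq0$ whenever $c_u>0$. These vectors $g_u$ span $\R^n$ because $h$ is full, so $\sum c_ug_{u,k}>0$. By \eqref{eq:balanced}, $b_{ki}\neq0$ for some $i$.

Mutate the chart at $k$. The images of $\theta_0$ and $-\theta_0$ have opposite nonzero $k$-th coordinates, while their $i$-th coordinates add up to $b_{ki}\theta_{0,k}\neq0$. So in the new chart $Z$ is a union of two linearly independent rays. This contradicts its convexity.
\end{proof}

\subsection{Deformation of the minimum}

Given finitely many balanced functions and a chart, choose a complete fan of strictly convex polyhedral cones on each of which all these functions are linear. A set $R$ consisting of one generator of each ray of such a fan will be called a \emph{test set}. It is finite.

Let $f$ be a balanced function with a negative value, and let $N$ be a norm. Put
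\[
\lambda(f,N)=\max_{\theta\neq0}\frac{-f(\theta)}{N(\theta)}>0,
\qquad h_{f,N}=f+\lambda(f,N)\,N.
\]
The maximum is attained on any test set for $f$ and $N$. So $h_{f,N}$ is a non-negative full balanced function with a zero in that test set.

\begin{Lem}\label{lem:deform}
For all such $f$ and $N$, we have $Z(h_{f,N})\subset|\Sigma|$.
\end{Lem}

\begin{proof}
Call $(f,N)$ \emph{good} if the conclusion holds. By Lemma \ref{lem:trap}, a pair which is not good satisfies $Z(h_{f,N})\cap|\Sigma|=\{0\}$.

(i) Suppose that $f_0$ and $f_1$ are negative at a common point, and let $M_0,M_1$ be norms. We claim that $(f_0,M_0)$ is good if and only if $(f_1,M_1)$ is good.

For $r\in[0,1]$, put $f_r=(1-r)f_0+rf_1$ and $M_r=(1-r)M_0+rM_1$. Each $f_r$ has a negative value, so $h_r=h_{f_r,M_r}$ is defined. Let $R$ be a test set for $f_0,f_1,M_0,M_1$. Then $\lambda(f_r,M_r)$ is a maximum over $R$, so it is continuous in $r$. Hence the sets
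\begin{align*}
A&=\{r\mid h_r(\rho)=0\text{ for some }\rho\in R\cap|\Sigma|\},\\
A'&=\{r\mid h_r(\rho)=0\text{ for some }\rho\in R\setminus|\Sigma|\}
\end{align*}
are closed. They cover $[0,1]$, and they are disjoint by Lemma \ref{lem:trap}. So one of them is empty, which proves the claim. In particular, goodness does not depend on the norm, and we may speak of good functions.

(ii) If $f$ is negative at a point $\theta_0$ of a cluster cone $C_t$, then $f$ is good.

Indeed, take a norm $N$ and a test set $R$ for $f,N,N_t$, and consider the norms $N+aN_t$ with $a>0$. We have
\[
\lambda(f,N+aN_t)\geq -f(\theta_0)/N(\theta_0)>0
\]
for all $a$. At a point $\rho\in R\setminus C_t$, the ratio $-f/(N+aN_t)$ tends to zero as $a\to\infty$. So for large $a$ the maximum is attained in $R\cap C_t$, and Lemma \ref{lem:trap} applies.

(iii) Now let $f$ be arbitrary. If $B$ is invertible, write $f=\sum c_uh_u$. At a point where $f$ is negative, some $h_u$ is negative. This $h_u$ is good by Lemma \ref{lem:signs}(1) and (ii), so $f$ is good by (i).

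If $B$ is singular, (H3) and Lemma \ref{lem:signs}(2) give a grading $\mu$ taking both signs on $|\Sigma|$. By (ii), both $\mu$ and $-\mu$ are good. The nonempty open set $\{f<0\}$ contains a point where $\mu\neq0$. Again $f$ is good by (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:principle}]
(1) Suppose that $f$ has a negative value, and choose a norm $N$. At a nonzero point of $Z(h_{f,N})$ we have $f=-\lambda(f,N)N<0$. This point lies in $|\Sigma|$ by Lemma \ref{lem:deform}.

(2) We may assume that $Z(h)$ contains a point $z\neq0$. Work in a chart $t$ whose cluster has positive coefficients in $h$, and choose $v$ with $v\cdot z>0$. Let $N$ be a norm and $R$ a test set for $h$ and $N$ in this chart.

For small $\varepsilon>0$, the function $f=h-\varepsilon\,v\cdot\theta$ is balanced by Lemma \ref{lem:norm}(1). It is negative at $z$, and positive at every $\rho\in R$ with $h(\rho)>0$. The set $R$ is also a test set for $f$ and $N$, so it contains a zero $\rho$ of $h_{f,N}$. Then $f(\rho)<0$, which forces $h(\rho)=0$. By Lemma \ref{lem:deform}, $\rho\in|\Sigma|$. Lemma \ref{lem:trap} completes the induction.
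\end{proof}

\section{Main results}\label{sec:results}

\subsection{Existence of a green to red sequence}

\begin{Thm}\label{thm:key}
A pattern satisfying \textup{(H1)--(H3)} is injective-reachable.
\end{Thm}

\begin{proof}
Fix a chart $t$ and omit it from the notation. For a cluster variable $x$, put
\[
\chi_x(\theta)=m_x\cdot\theta+\psi_x(\theta)=\max\{(m_x-m)\cdot\theta\mid m\in\supp F_x\}.
\]
Since $m_x$ is the largest exponent of $F_x$, the function $\chi_x$ is non-negative and vanishes on the negative orthant. Let $K\subset\R^n$ be the closure of the convex cone generated by the codegrees $\eta_x$ of all cluster variables. It contains every $e_i$, and $|\Sigma|\subset DK$.

\emph{Suppose first that $K=\R^n$.} A dense convex subset of $\R^n$ is all of $\R^n$, so $-\sum_ie_i$ is a non-negative combination of codegrees. This gives a finite relation $\sum_xc_x\eta_x=0$ with $c_x\geq0$, in which all the $x_{i;t}$ have positive coefficients. By \eqref{eq:codegree}, the function
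\[
h=\sum_xc_x\chi_x
\]
is balanced, with $\ell=\sum c_xm_x$. It is full and non-negative, and it vanishes on the negative orthant. By Proposition \ref{prop:principle}(2), that orthant lies in a cluster cone. The pattern is injective-reachable by Lemma \ref{lem:negative}.

\emph{Suppose now that $K\neq\R^n$.} We derive a contradiction. The cone
\[
K^*=\{q\in\R^n\mid q^TD\eta\geq0\text{ for all }\eta\in K\}
\]
is nonzero and lies in the positive orthant. So $P=\{q\in K^*\mid\sum_iq_i=1\}$ is nonempty, compact and convex. The bilinear form $\beta(p,q)=-q^TDBp$ vanishes on the diagonal. By von Neumann's minimax theorem,
\[
\max_{p\in P}\min_{q\in P}\beta(p,q)=\min_{q\in P}\max_{p\in P}\beta(p,q)\geq0.
\]
Hence there is $p\in P$ with $q^TD(-Bp)\geq0$ for all $q\in K^*$. As $K$ is a closed convex cone, this means that $-Bp\in K$. We can therefore write
\[
-Bp=\sum_xc_x\eta_x+w,
\]
with finitely many $c_x\geq0$ and with $w\in\R^n$ as small as we wish.

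Use (H2) to fix data $u_i$ with $g_{u_i}=-e_i$, independently of the choice of $w$. Define
\[
f(\theta)=p\cdot\theta+\sum_xc_x\chi_x(\theta)+\sum_i[-w_i]_+\psi_{u_i}(\theta).
\]
This function is balanced. To see this, take $\ell=p+\sum c_xm_x$, and use the coefficient $c_x$ for $x$, the coefficient $[-w_i]_+$ for $u_i$, and the additional coefficient $[w_i]_+$ for $x_{i;t}$. Then
\[
B\ell+\sum_xc_xg_x+w=Bp+\sum_xc_x\eta_x+w=0.
\]
We have $f(\theta)\geq p\cdot\theta$ everywhere. Since $p\in K^*$ and $|\Sigma|\subset DK$, it follows that $f\geq0$ on $|\Sigma|$. On the other hand, at $\theta_*=(-1,\dots,-1)$,
\[
f(\theta_*)=-1+\sum_i[-w_i]_+\psi_{u_i}(\theta_*),
\]
which is negative for small $w$. This contradicts Proposition \ref{prop:principle}(1).
\end{proof}

\begin{Cor}\label{cor:data}
Suppose that, for some seed $t$, every $g\in\Z^n$ equals $g_u^t$ for a pointed datum $u$. Then every minimal face which is not injective-reachable is exceptional. In particular, the pattern is injective-reachable or has an exceptional face.
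\end{Cor}

\begin{proof}
The maps \eqref{eq:g} are bijections of $\Z^n$, so the assumption holds at every seed. By restriction, every face satisfies (H2). A minimal face as in the statement satisfies (H1). By Theorem \ref{thm:key}, it violates (H3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
The pointed elements of $\cU$ provide the data needed in Corollary \ref{cor:data}. A skew-symmetrizable matrix has even rank, so an exceptional face has an odd number of vertices.
\end{proof}

\subsection{Bases parametrized by tropical points}

\begin{Lem}\label{lem:deformation}
If the pattern has an exceptional face, then there are cluster monomials $M\neq M'$ such that $M+M'$ is pointed at the same tropical point as $M$.
\end{Lem}

\begin{proof}
Let $(t,J)$ be the face. As its corank is one, a positive grading is given by an integer vector $m\neq0$ with $B^t_{J\times J}m=0$. Extend $m$ by zero to $\Z^n$. The projection $\theta\mapsto\theta_J^t$ sends $|\Sigma|$ into the cluster fan of the face, so $m\cdot\theta^t\geq0$ on $|\Sigma|$.

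In the seed $t$, the Laurent monomial $y(t)^m=x^{\tB m}$ does not involve the variables indexed by $J$. It differs from $1$ because $\tB$ has full rank. Let $M$ be a large power of the product of all the other variables of $t$, including the frozen ones. Then $M$ and $M'=My(t)^m$ are distinct cluster monomials.

Let $s$ be any seed. By \cite[Proposition 3.13]{FZ4} and Theorem \ref{thm:known}(1),
\[
y(t)^m=y(s)^{m'}\,G_1(y(s))/G_2(y(s)),
\]
where $m'\in\Z^n$ and $G_1,G_2$ are polynomials with constant term $1$. Substitute $y_i(s)=e^{-r\theta_i^s}$, with $\theta$ in the interior of $C_s$, and let $r\to\infty$. We obtain $m'\cdot\theta^s=m\cdot\theta^t\geq0$. Hence $m'\in\N^n$, and $m'\neq0$ because $m\neq0$.

Comparing leading terms in $G_2M'=y(s)^{m'}G_1M$, we see that the leading monomial of $M'$ in the seed $s$ is $y(s)^{m'}$ times that of $M$. So $M+M'$ is pointed in $s$ with the same degree as $M$.
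\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (a). Then (c) holds by \cite[Theorem 1.2.1]{Qin}. Every face is injective-reachable by Lemma \ref{lem:negative}, so no face is positively graded, and (b) holds.

The implication (b)$\Rightarrow$(a) follows from Theorem \ref{thm:minimal}.

Finally, assume that (c) holds and (a) fails. By Theorem \ref{thm:minimal}, there is an exceptional face. Take $M$ and $M'$ as in Lemma \ref{lem:deformation}, and take a basis parametrized by tropical points. By (c), it contains $M$ and $M'$. Replacing $M$ by $M+M'$ gives another such basis, which does not contain $M$. This contradicts (c).
\end{proof}

\subsection{Jacobian algebras}

\begin{proof}[Proof of Theorem \ref{thm:jacobian}]
If $Q$ is injective-reachable, then $J_{(Q,W)}$ is finite dimensional (see \cite[Remark 1.2.7]{Qin} and \cite{DK}), and no face is positively graded.

Conversely, suppose that $J_{(Q,W)}$ is finite dimensional. For each $g\in\Z^n$ there is a generic decorated representation with $g$-vector $g$. By Plamondon \cite[Theorem 1.3]{Pla} and its proof, mutation carries it to the generic decorated representation whose $g$-vector is given by \eqref{eq:g}. Their $F$-polynomials have constant term $1$ and satisfy \eqref{eq:F}, by \cite[Lemma 5.2]{DWZ}. This is the compatible pointedness of generic cluster characters used in \cite[Section 5.2]{Qin}. So every $g$ comes from a pointed datum, and Corollary \ref{cor:data} applies.
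\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equivalence}]
Condition (1) implies (2) and (3) by \cite{GHKK,Qin}, and it implies (5) as above. Non-degenerate potentials exist over $\C$, so (5) implies (4).

Each of (2), (3) and (4) provides a pointed datum for every $g\in\Z^n$. For (2) this is the definition, for (3) it is \cite[Theorem A.1.4]{Qin}, and for (4) it was shown in the preceding proof. So each of them implies (1), by Corollary \ref{cor:data}. The last assertions are then \cite[Theorems 1.2.3 and 1.2.4]{Qin}.
\end{proof}

\section{Related topics and discussion}\label{sec:discussion}

\subsection{A local-to-global statement}

Theorem \ref{thm:key} has a consequence in which gradings do not appear.

\begin{Cor}
Suppose that all proper faces are injective-reachable and that $\dim\ker B\neq1$, as happens whenever $n$ is even. Then $\cU$ has a basis parametrized by tropical points if and only if there is a green to red sequence.
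\end{Cor}

\subsection{Small quivers}

A pattern with one vertex is injective-reachable, so an exceptional face has at least three vertices. For a quiver on three vertices with $B\neq0$, the kernel of $B$ is spanned by $(b_{23},b_{31},b_{12})$. Its entries are nonzero and of one sign exactly when the quiver is an oriented cycle. Thus the exceptional quivers on three vertices are the \emph{cluster-cyclic} ones, whose whole mutation class consists of oriented cycles. They are classified in \cite{BBH}.

Consequently, Corollary \ref{cor:equivalence} applies to every quiver on at most four vertices whose mutation class contains no cluster-cyclic triangle as a full subquiver.

\subsection{What remains open}

Exceptional patterns lie on both sides of the Fock--Goncharov conjecture. All theta functions are Laurent polynomials for the Markov quiver, but not for the oriented triangle with triple arrows; see \cite{GHKK,Zhou}. In view of Theorem \ref{thm:minimal}, the next step towards a complete answer is the following.

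\begin{Quest}
Which exceptional patterns with injective-reachable proper faces have an element pointed at every tropical point?
\end{Quest}

Our method reaches the negative orthant because the functions $\chi_x$ vanish on it. We have no substitute for these functions at an arbitrary chamber of the scattering diagram. So we do not know whether every rigid object in the cluster category of an injective-reachable quiver is reachable by mutations.

\end{document}
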